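\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{The four-dimensional untwisting number is not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The algebraic untwisting number of a knot is determined by its Blanchfield form. It bounds from above the four-dimensional untwisting number, which is the least number of blow-ups of the $4$-ball, of either sign, after which the knot bounds a locally flat nullhomologous disk. We show that no algorithm computes the latter number, even up to a bounded error, and even on a sequence of knots with a common Blanchfield form. The same holds for the topological stabilizing number and for Cha's minimal second Betti number. The proof encodes an arbitrary Diophantine equation in the Alexander module and its twisted analogues. Our obstruction applies to every $4$-manifold with the right boundary and first homology, whatever its fundamental group and signature.
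\end{abstract}
\maketitle

\section{Introduction}

No algorithm is known for the unknotting number $u(K)$ of a knot, and one reason to introduce variants of $u$ is the hope that they are easier to determine. The \emph{untwisting number} $tu(K)$ counts full twists on bundles of strands of algebraic count zero, instead of crossing changes. Stopping at any knot with Alexander polynomial one gives the algebraic versions $u_a(K)$ and $tu_a(K)$. Borodzik and Friedl \cite{BF14,BF15} expressed $u_a$ in terms of the Blanchfield form, and Ince \cite{Ince} proved that $tu_a=u_a$.

These proofs pass through dimension four. A twist is a blow-up, and a knot with Alexander polynomial one is topologically slice \cite{FQ}. So $tu_a(K)$ is an upper bound for the \emph{four-dimensional untwisting number} $tu_4(K)$: the least value of $a+b$ such that $K$ bounds a locally flat nullhomologous disk in $B^4\#^a\CP\#^b\overline{\CP}$. The disks coming from $tu_a$ have complements with infinite cyclic fundamental group, and this is what reduces the problem to linear algebra. We ask what remains computable when that restriction is dropped.

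The \emph{stabilizing number} $sn(K)$ of a knot with Arf invariant zero is defined in the same way using copies of $S^2\times S^2$ \cite{CN}. Both numbers, as well as the topological $4$-genus $g_4(K)$, are controlled by Cha's \emph{minimal second Betti number} $\beta(K)$ \cite{Cha08}. This is the least value of $b_2(X)$ over topological $4$-manifolds $X$ bounded by the $0$-surgery $M(K)$ for which $H_1(M(K))\to H_1(X)$ is an isomorphism. Our main result is the following.

\begin{thm}\label{thm:main}
Let $S\subset\Z$ be recursively enumerable and let $h\geq1$. For every sufficiently large $g$ there is a computable sequence of diagrams of knots $K_\nu$, $\nu\in\Z$, with Arf invariant zero and a common Blanchfield form, such that:
\begin{enumerate}
\item if $\nu\in S$, then $g_4(K_\nu)\leq g$, $sn(K_\nu)\leq g$, $tu_4(K_\nu)\leq2g+1$ and $\beta(K_\nu)\leq 2g$;
\item if $\nu\notin S$, then $\beta(K_\nu)\geq2g+2h$, and hence $tu_4(K_\nu)\geq 2g+2h$, $sn(K_\nu)\geq g+h$ and $g_4(K_\nu)\geq g+h$.
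\end{enumerate}
\end{thm}

In particular $tu_a$ is constant along the sequence, while $tu_4$ detects membership in $S$. Taking $S$ to be undecidable gives:

\begin{thm}\label{thm:undecidable}
For every sufficiently large $m$, no algorithm decides whether a given knot satisfies $tu_4(K)\leq m$. No algorithm computes $tu_4$ up to a bounded additive error. Both statements also hold for $\beta$, $sn$ and $g_4$.
\end{thm}

Undecidability in dimension four usually follows Markov and places a complicated group in the ambient manifold; see \cite{KLR,DKLR} for recent results. Here the ambient manifolds are simply connected, and we have no control over the group of a disk complement. For some related invariants of links, NP-hardness was proved in \cite{dMRST}.

The argument has three steps. A $4$-manifold with small $b_2$ can kill only a limited part of the Alexander module, and we regard the part that it kills as a guess at a solution of a system of equations. If the guess is wrong, a Casson--Gordon character produces more twisted homology than the manifold can absorb. If the guess is right, the group elements responsible for that homology generate a perfect normal subgroup, which Freedman's theory removes at no cost.

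Several of these ideas have predecessors. Forcing infection curves to die by means of $L^2$-signatures goes back to Cochran--Orr--Teichner \cite{COT} and was used for $\beta$ by Cha \cite{Cha08}. Combining amenable signatures with metabelian twisted homology to bound $g_4$ is due to Cha, Miller and Powell \cite{CMP}, whose work is the closest to our lower bound. Proposition \ref{prop:surgery} combines the plus construction of Freedman--Quinn \cite[Chapter 11]{FQ} with a version of the infection theorems of Cochran--Friedl--Teichner \cite{CFT} and Powell \cite{Powell}. Multiplication is encoded by collinearity, as in von Staudt's constructions.

We do not settle whether $u$ or $tu$ itself is computable. The upper bound uses topological surgery, so we also obtain nothing for the smooth invariants. The threshold $m$ is large, and the case of sliceness is not decided here.

Section \ref{sec:prelim} collects the tools. Section \ref{sec:construction} builds the knots, and Sections \ref{sec:upper} and \ref{sec:lower} prove the two halves of Theorem \ref{thm:main}.

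\textbf{Convention.} Manifolds are compact, connected and oriented, and $4$-manifolds are topological unless called smooth. We write $E(K)$ for the exterior of $K$, $[x,y]=xyx^{-1}y^{-1}$, and $G'$, $G''$ for derived subgroups. The variable $t$ acts on an Alexander module by conjugation by the meridian $\mu$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Four-dimensional untwisting}

We say that $X$ \emph{cobounds} $M(K)$ if $\partial X=M(K)$ and $H_1(M(K))\to H_1(X)$ is an isomorphism. Then $H_2(X)\cong H^2(X,\partial X)$ is free, so $\dim H_2(X;\F_p)=b_2(X)$ for every prime $p$.

The exterior of a nullhomologous disk in a simply connected manifold with boundary $S^3$ cobounds $M(K)$ and has the same $b_2$ as that manifold. Gluing $S^1\times(\text{handlebody})$ suitably to the exterior of a genus $g$ surface in $B^4$ gives a cobounding manifold with $b_2=2g$ \cite{Cha08,CMP}. Thus
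\begin{equation}\label{eq:lower}
\beta\leq tu_4,\qquad \beta\leq2\,sn,\qquad \beta\leq2g_4 .
\end{equation}
For knots with Arf invariant zero we also have
\begin{equation}\label{eq:upper}
sn\leq g_4,\qquad tu_4\leq2\,sn+1 .
\end{equation}
The first inequality is a theorem of Conway and Nagel \cite{CN}. The second holds because $(S^2\times S^2)\#\CP\cong\CP\#\CP\#\overline{\CP}$.

\subsection{Infection and $\rho$-invariants}

Let $R$ and $J$ be knots, and let $\eta_1,\dots,\eta_m\subset E(R)$ be nullhomologous curves which form an unlink in $S^3$. Replace a neighborhood of each $\eta_i$ by a copy $E_i$ of $E(J)$, exchanging meridian and longitude. This turns $R$ into a knot $K=R(\eta;J)\subset S^3$ with the same Blanchfield form. There is an epimorphism $\pi_1E(K)\to\pi_1E(R)$ which abelianizes each $\pi_1E_i$ and sends its meridian to $\eta_i$. The quotient of $\pi_1E(K)$ by the normal closure of all the $\pi_1E_i$ is $\pi_1E(R)/\nc{\eta_1,\dots,\eta_m}$.

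We use three facts about the Cheeger--Gromov invariant $\rho(M,\psi)$ of a closed $3$-manifold $M$ with a homomorphism $\psi\colon\pi_1M\to\Gamma$.

\begin{thm}\label{thm:rho}\
\begin{enumerate}
\item \cite{ChG} There is a constant $C(M)$ such that $|\rho(M,\psi)|\leq C(M)$ for all $\psi$.
\item \cite{CO,Cha14} Suppose that $\Gamma$ has a finite subnormal series whose quotients are abelian, with no torsion prime to a fixed prime $p$. If $X$ cobounds $M(K)$ and $\psi$ extends over $\pi_1X$, then $|\rho(M(K),\psi)|\leq2b_2(X)$.
\item \cite{CHL,CO} Let $K=R(\eta;J)$ and suppose that each $\psi(\pi_1E_i)$ is abelian. Then $\psi$ induces a homomorphism $\psi_R$ on $\pi_1M(R)$, and
\[
\rho(M(K),\psi)=\rho(M(R),\psi_R)+\sum_i\rho_{d_i}(J).
\]
Here $d_i$ is the order of $\psi_R(\eta_i)$, and $\rho_d(J)$ is the average of the Tristram--Levine signature of $J$ over the $d$-th roots of unity, or over the circle if $d=\infty$.
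\end{enumerate}
\end{thm}

Part (2) follows from the formula $\rho=\sigma^{(2)}(X)-\sigma(X)$ and the inequality $\dim^{(2)}H_2(X;\mathcal N\Gamma)\leq\dim H_2(X;\F_p)$ of the cited papers.

The signature function of a trefoil $T$ vanishes on the arc $|\theta|<\pi/3$, and equals $2$ (for a suitable handedness) outside its closure. That closed arc contains $2\lfloor d/6\rfloor+1\leq d/2$ of the $d$-th roots of unity when $d\geq2$. Therefore
\begin{equation}\label{eq:trefoil}
\rho_1(T)=0,\qquad \rho_d(T)\geq1\quad\text{if $d>1$ is a prime power or $d=\infty$.}
\end{equation}

\subsection{Twisted homology}

Let $D$ be a principal ideal domain. We write $m(H)$ for the least number of generators of a finitely generated $D$-module $H$. This number does not increase on passing to a submodule or a quotient. A character $\psi$ with values in $D^\times$ defines a local system $D_\psi$. The next lemma is a form of ``half lives, half dies''; compare \cite{CG,CMP}.

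\begin{lem}\label{lem:duality}
Let $X$ be a $4$-manifold with boundary $M$, and let $\psi\colon\pi_1X\to D^\times$. Let $L^\pm$ be the image of $H_1(M;D_{\psi^{\pm1}})$ in $H_1(X;D_{\psi^{\pm1}})$. Then
\[
m\bigl(H_1(M;D_\psi)\bigr)\leq m(L^+)+m(L^-)+\rk H_2(X;D_{\psi^{-1}}).
\]
\end{lem}

\begin{proof}
The kernel of $H_1(M;D_\psi)\to L^+$ is the image of $H_2(X,M;D_\psi)$. By Poincar\'e duality it is isomorphic to the image of the restriction $H^2(X;D_\psi)\to H^2(M;D_\psi)$. By the universal coefficient theorem, $H^2(X;D_\psi)$ is the sum of a free module of rank $\rk H_2(X;D_{\psi^{-1}})$ and of $\Ext(H_1(X;D_{\psi^{-1}}),D)$. On the second summand the restriction factors through $\Ext(L^-,D)$, which needs at most $m(L^-)$ generators.
\end{proof}

\subsection{Topological surgery}

Polycyclic groups are good in the sense of \cite{FQ}. So the sphere embedding theorem takes the following form, where $\lambda$ and $\widetilde\mu$ denote equivariant intersection and self-intersection numbers.

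\begin{thm}[\cite{FQ,DET,PRT}]\label{thm:sphere}
Let $W$ be a $4$-manifold with polycyclic fundamental group. Let $f_i,g_i$, $1\leq i\leq s$, be framed immersed spheres with $\lambda(f_i,f_j)=0$, $\widetilde\mu(f_i)=0$ and $\lambda(f_i,g_j)=\delta_{ij}$. Then the $f_i$ are regularly homotopic to disjoint locally flat framed spheres with geometrically dual immersed spheres. Surgery on them preserves $\pi_1W$ and $\partial W$, and lowers the Euler characteristic by $2s$.
\end{thm}

\section{From Diophantine equations to knots}\label{sec:construction}

Fix $S$ and $h$ as in Theorem \ref{thm:main}. Put $\OO=\Z[t]/(t^2-t+1)$, the Alexander module of the trefoil. In this ring $t^6=1$ and $t-1$ is a unit.

\subsection{The module}

By Matiyasevich's theorem \cite{Mat}, $S$ is Diophantine. After introducing auxiliary unknowns, we obtain a finite system of equations in $X_0,\dots,X_q$, each of one of the forms
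\[
X_i=1,\qquad X_i+X_j=X_k,\qquad X_iX_j=X_k,
\]
which has an integer solution with $X_0=\nu$ exactly when $\nu\in S$.

Let $I_1$ be the free $\OO$-module on $e,f,u_0,\dots,u_q,v_0,\dots,v_q$. Consider the following pairs of elements of $I_1$:
\[
\begin{array}{ll}
(u_i,e),\ (v_i,f),\ (u_i+v_i,e+f)&\text{for each }i,\\
(u_i-e,0)&\text{for each equation }X_i=1,\\
(u_i+u_j-u_k,0)&\text{for each equation }X_i+X_j=X_k,\\
(u_i+v_k,e+v_j)&\text{for each equation }X_iX_j=X_k.
\end{array}
\]
Let $I=I_1^{\oplus h}$, let $n$ be its rank over $\OO$, and put $d=n-2h$. Let $\mathcal C$ be the set of all the pairs above in all $h$ summands. Let $Z_\nu\subset I$ consist of the $h$ copies of $u_0-\nu e$.

\begin{defn}
An $\OO$-linear map $\varphi$ defined on $I$ is \emph{$\nu$-admissible} if it vanishes on $Z_\nu$ and $\varphi(a)\in\Z\varphi(b)$ for every $(a,b)\in\mathcal C$.
\end{defn}

\begin{lem}\label{lem:encoding}\
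\begin{enumerate}
\item If $\nu\in S$, there is a $\nu$-admissible surjection $I\to\OO^{2h}$ whose kernel is generated by $d$ elements.
\item If some $\nu$-admissible map has image of $\OO$-rank greater than $h$, then $\nu\in S$.
\end{enumerate}
\end{lem}

\begin{proof}
Given a solution $(x_i)$ with $x_0=\nu$, divide each summand by the elements $u_i-x_ie$ and $v_i-x_if$. This proves (1).

For (2), the image of some summand has rank at least two. It is generated by $\varphi(e)$ and $\varphi(f)$, so these are independent. The pairs in the first row give integers $x_i$ with $\varphi(u_i)=x_i\varphi(e)$ and $\varphi(v_i)=x_i\varphi(f)$. The next two rows give the linear equations. The last row says that $(x_i,x_k)\in\Z(1,x_j)$, that is, $x_k=x_ix_j$. Finally $x_0=\nu$.
\end{proof}

\subsection{The groups}

Let $\Pi$ be the group of the connected sum $T_n$ of $n$ trefoils. It is generated by $n+1$ meridians $\mu=\mu_0,\mu_1,\dots,\mu_n$. We identify $\Pi'/\Pi''$ with $I$. The group $\Pi/\Pi''=I\rtimes\Z$ is polycyclic, hence finitely presented. So $\Pi''$ is the normal closure of finitely many elements $b_2,\dots,b_s$. Put
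\[
G_0=\Pi/[\Pi,\Pi''].
\]
The subgroup $G_0''$ is central and is generated by $b_2,\dots,b_s$, so $G_0$ is polycyclic. Moreover,
\begin{equation}\label{eq:central}
\mu^6\text{ is central in }G_0 .
\end{equation}
Indeed, $x\mapsto[\mu^6,x]$ takes values in $G_0''$ and is therefore a homomorphism to an abelian group. It kills $\mu$, which generates $H_1(G_0)$.

We now choose three constants, in this order:
\begin{equation}\label{eq:constants}
2k\geq(n+1)(s-1+s|\mathcal C|),\qquad g=k+d,\qquad N=12(g+h).
\end{equation}
The integer $k$ may be arbitrarily large, so $g$ may be any sufficiently large integer.

For each $\gamma=(a,b)\in\mathcal C$, choose lifts of $a$ and $b$ to $\Pi'$, and call them $a$ and $b_1$. Introduce new generators $y_{\gamma,1},\dots,y_{\gamma,N}$, and set $y_{\gamma,j}=1$ for $j\notin\{1,\dots,N\}$. Define
\begin{equation}\label{eq:w}
w_{\gamma,j}=a\,y_{\gamma,j}\,a^{-1}\,y_{\gamma,j}^{-2}\prod_{l=1}^s[b_l,y_{\gamma,j+l}],\qquad 1-s\leq j\leq N .
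\end{equation}
Write $F(y)$ for the free group on all the new generators, and put
\[
Q_0=(\Pi*F(y))\big/\nc{w_{\gamma,j}:\gamma\in\mathcal C,\ 1\leq j\leq N}.
\]
These relations show first that the $y_{\gamma,j}$ lie in $Q_0'$, and then that they lie in $Q_0''$. Hence $Q_0''$ contains the set
\[
\mathcal W=\{b_2,\dots,b_s\}\cup\{w_{\gamma,j}:\gamma\in\mathcal C,\ 1-s\leq j\leq0\}.
\]
Finally let
\[
Q=Q_0\big/\nc{[\mu_i,w]:0\leq i\leq n,\ w\in\mathcal W}.
\]
Killing all the $y_{\gamma,j}$ turns $Q$ into $G_0$.

Each $\mu_i$ is conjugate to $\mu$. So $Q$ is obtained from $Q_0$ by adding $2k$ relations $[\mu,c_j]=1$ with $c_j\in Q_0''$, some of which may be trivial. It is essential that this number of relations does not depend on $N$.

\subsection{A model surface}

\begin{prop}\label{prop:model}
There is a knot $R$ bounding a smooth surface $F_1\subset B^4$ of genus $k$ such that:
\begin{enumerate}
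\item $\pi_1(B^4-F_1)\cong Q$, and $\pi_1E(R)\to Q$ is onto and sends a meridian to $\mu$;
\item the Alexander module of $R$ is $\OO^{2n+2k}$.
\end{enumerate}
\end{prop}

\begin{proof}
We first realize $Q_0$ by a disk. The knot $R_*=T_n\#-T_n$ bounds a standard disk with group $\Pi$, and $\pi_1E(R_*)\to\Pi$ is onto. Away from $R_*$, attach to $B^4$ a $1$-handle for each generator $y_{\gamma,j}$. Take the standard attaching circles for cancelling $2$-handles, representing the elements $y_{\gamma,j}^{-1}$.

For $1\leq j\leq N$, lift $w_{\gamma,j}$ to $\pi_1E(R_*)*F(y)$ by lifting $a$ and the $b_l$ to the commutator subgroup of $\pi_1E(R_*)$. The lift equals $y_{\gamma,j}^{-1}$ modulo the normal closure of the meridian. By pushing fingers across $R_*$, we can therefore make the attaching circles represent these lifts. If we ignore $R_*$, this is an isotopy of the attaching link, so the handles still cancel. We obtain a smooth disk in $B^4$ with group $Q_0$. Call its boundary $R_0$.

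The handles give a cobordism $C$ from $E(R_*)$ to $E(R_0)$. Seen from $E(R_0)$ it has only $2$- and $3$-handles. So $\pi_1E(R_0)$ surjects onto $\pi_1C$, and hence onto $Q_0$. The abelianized Fox matrix of the words $w_{\gamma,j}$ with respect to the $y_{\gamma,j}$ is minus the identity. Thus $H_*(C,E(R_*);\Z[t^{\pm1}])=0$, and by duality the same holds for $(C,E(R_0))$. It follows that $R_0$ has Alexander module $\OO^{2n}$.

Next we add the relations $[\mu,c_j]=1$. Lift each $c_j$ to $\pi_1E(R_0)''$, and write it as a product of commutators of nullhomologous loops. These loops form a wedge of circles, based next to $R_0$, on which the abelianization map to $S^1$ is nullhomotopic. So some Seifert surface $\Sigma$ for $R_0$ misses the wedge. Each $c_j$ is then represented by a loop in $S^3-\Sigma$ which has linking number zero with every cycle on $\Sigma$.

In a small ball near the base point, stabilize $\Sigma$ by $k$ copies of the standard genus one surface of the unknot. Each copy has Seifert matrix $U=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Then attach $2k$ bands to a short arc of the boundary, in $k$ interlaced pairs, with the $j$-th band following $c_j$. Let $R$ be the boundary of the resulting surface.

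We may twist the bands, change crossings between them, and link them with the stabilizing handles. None of this changes the classes of their cores in $\pi_1E(R_0)$. In this way the new part of the Seifert matrix can be made a block sum of $k$ copies of any $4\times4$ matrix $V$ such that
\[
V\text{ has upper left block }U,\qquad V-V^T=(U-U^T)\oplus(U-U^T).
\]

The Seifert form of $T\#-T$ has this shape. Indeed, write it as $V_T\oplus-V_T$ with $V_T=\left(\begin{smallmatrix}-1&1\\0&-1\end{smallmatrix}\right)$, in the basis $p,q,p',q'$. The vectors $p+p'$ and $p+p'+q$ span a block $U$, and they extend to a symplectic basis. With this choice of $V$, the knot $R$ has Alexander module $\OO^{2n}\oplus\OO^{2k}$.

Let $F_1$ be the union of the disk for $R_0$ and the $2k$ bands. It has genus $k$. The $j$-th band adds a $2$-handle to the exterior which identifies $\mu$ with $c_j\mu c_j^{-1}$, so the group of $F_1$ is $Q$. The exterior of the band cobordism has only $2$-handles when seen from either end. This gives the surjectivity in (1).
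\end{proof}

\subsection{The knots}

The kernel of $\pi_1E(R)\to Q\to G_0$ lies in the commutator subgroup. It has a finite set of normal generators, because $G_0$ is finitely presented. For each $z\in Z_\nu$, choose $\zeta_z\in\pi_1E(R)'$ mapping to $z\in I=G_0'/G_0''$. We take $\zeta_z=\tilde u_0\tilde e^{-\nu}$, for fixed lifts of the relevant copies of $u_0$ and $e$.

Let $\eta^\nu$ be a link in $E(R)$ whose components represent the chosen normal generators and the $h$ elements $[\mu,\zeta_z]$. By changing crossings of $\eta^\nu$ with itself, make it an unlink in $S^3$. Let $J$ be the connected sum of an even number of copies of $T$, this number being greater than $C(M(R))+4(g+h)$. Define
\[
K_\nu=R(\eta^\nu;J).
\]
The knots $R$ and $J$ do not depend on $\nu$, so a diagram of $K_\nu$ can be computed from $\nu$. Every $K_\nu$ has the Blanchfield form of $R$. Its determinant is a power of $9$, so its Arf invariant is zero.

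\section{A solution gives a small surface}\label{sec:upper}

We begin with the surgery argument.

\begin{prop}\label{prop:surgery}
Let $F\subset B^4$ be a smooth surface bounded by a knot $R$, and put $\pi=\pi_1(B^4-F)$. Let $P$ be a perfect normal subgroup of $\pi$ such that $G=\pi/P$ is polycyclic. Suppose that every component of $\eta$ represents an element of $P$ and that $J$ has Arf invariant zero. Then $R(\eta;J)$ bounds a locally flat surface in $B^4$ homeomorphic to $F$.
\end{prop}

\begin{proof}
Let $W_0$ be the exterior of $F$; it is spin. As $G$ is finitely presented, $P$ is normally generated by finitely many disjoint interior circles $\gamma_i$. Surger these circles with framings compatible with the spin structure. We get a spin manifold $W_1$ with $\pi_1W_1=G$ and with disjoint framed belt spheres $g_i$.

Since $P$ is perfect, a push-off of $\gamma_i$ lifts to a nullhomologous loop in the $G$-cover of the complement of the circles. Capping off a bounding $2$-chain with the surgery disk gives a class
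\[
f_i\in H_2(W_1;\Z[G])=\pi_2W_1,\qquad \lambda(f_i,g_j)=\delta_{ij}.
\]
As $W_1$ is spin, $f_i$ has a framed immersed representative. Replace $f_i$ by
\[
f_i-\widetilde\mu(f_i)g_i-\sum_{j<i}\lambda(f_i,f_j)g_j ,
\]
using any representative of $\widetilde\mu(f_i)$ in $\Z[G]$. Then $\lambda(f_i,f_j)=0$ and $\widetilde\mu(f_i)=0$ for all $i,j$.

The Arf invariant detects $\Omega_3^{\mathrm{Spin}}(S^1)$. So $M(J)$ is cobounded by a spin manifold $V$ with $\pi_1V=\Z$. The intersection form of $V$ is even and unimodular. After adding copies of the $E_8$-manifold, of the appropriate sign, we may assume that it is hyperbolic. All classes in $H_2(V)$ are spherical, since $H_2(\Z)=0$.

For each component $\eta_j$, glue a copy of $V$ to $W_1$ by identifying the surgery solid torus in $M(J)$ with a neighborhood of $\eta_j$. The result $W_2$ has fundamental group $G$. Its boundary is obtained from $\partial W_0$ by replacing $E(R)$ with $E(R(\eta;J))$.

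Each $\pi_1V$ maps trivially to $G$, because $\eta_j\in P$. So a hyperbolic basis of $H_2(V)$ gives framed spheres which satisfy the hypotheses of Theorem \ref{thm:sphere} in $W_2$. They are disjoint from the $f_i$ and $g_i$. Apply that theorem to all these spheres together. We obtain $W_3$ with $\pi_1W_3=G$, $\partial W_3=\partial W_2$ and $\chi(W_3)=\chi(W_0)$.

Now glue $F\times D^2$ back in. The resulting manifold has boundary $S^3$, Euler characteristic $1$ and fundamental group $G/\nc{\mu}=1$. It is therefore contractible, and by Freedman's theorem it is homeomorphic to $B^4$. The required surface is $F\times\{0\}$.
\end{proof}

\begin{thm}\label{thm:upper}
If $\nu\in S$, then $g_4(K_\nu)\leq g$.
\end{thm}

\begin{proof}
Let $\varphi\colon I\to\OO^{2h}$ be as in Lemma \ref{lem:encoding}(1). Choose $z_1,\dots,z_d\in\Pi'$ representing generators of its kernel. Add $d$ tubes to $F_1$, the $i$-th along the loop $z_i$. This gives a smooth surface $F$ of genus $k+d=g$ bounded by $R$, and by \cite{Boyle} its group is
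\[
\pi=Q\big/\nc{[\mu,z_1],\dots,[\mu,z_d]}.
\]
Let $P$ be the normal closure of the $y_{\gamma,j}$ in $\pi$, and let $G=\pi/P$.

The group $G$ is a quotient of $G_0$, so it is polycyclic, and $G''$ is central and generated by $b_2,\dots,b_s$. Since $t-1$ is a unit of $\OO$, we have $G'/G''=I/\ker\varphi$. In particular each $\zeta_z$ maps into $G''$, and so $[\mu,\zeta_z]\in P$. The other components of $\eta^\nu$ are already trivial in $G_0$. By Proposition \ref{prop:surgery}, it remains to show that $P$ is perfect.

Regard $P/P'$ as a $\Z[G]$-module, generated by the $y_{\gamma,j}$. For $j\leq0$, the word $w_{\gamma,j}$ lies in $P$ and commutes with $\mu_0,\dots,\mu_n$, which generate $G$. These words therefore span a submodule $Z$ on which $G$ acts trivially.

Fix $\gamma=(a,b)$ and drop it from the notation. Let $H\subset G$ be the abelian subgroup generated by $b_1,\dots,b_s$. It contains $a$, because $\varphi(a)\in\Z\varphi(b)$. Let $L$ be the $\Z[H]$-submodule of $(P/P')/Z$ generated by $y_1,\dots,y_N$. All the words \eqref{eq:w} vanish in $L$. This says exactly that
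\[
\Bigl((a-2)+\sum_{l=1}^s(b_l-1)x^{-l}\Bigr)\Bigl(\sum_{j=1}^Ny_jx^j\Bigr)=0\qquad\text{in }L[x^{\pm1}].
\]
The elements $b_l-1$ generate the augmentation ideal of $\Z[H]$, and $a-2$ has augmentation $-1$. So the first factor is nonzero modulo every maximal ideal $\mathfrak m$ of $\Z[H]$. Over the field $\Z[H]/\mathfrak m$, multiplication by a nonzero Laurent polynomial is injective. Hence $L=\mathfrak mL$ for every $\mathfrak m$, and $L=0$ by Nakayama's lemma.

This holds for every $\gamma$, so $P/P'=Z$, and $G$ acts trivially on $P/P'$. For $1\leq j\leq N$, the relation $w_{\gamma,j}=1$ now reads $-y_{\gamma,j}=0$. Thus $P=P'$.
\end{proof}

\section{A small four-manifold gives a solution}\label{sec:lower}

\begin{thm}\label{thm:lower}
If $\beta(K_\nu)<2g+2h$, then $\nu\in S$.
\end{thm}

Throughout this section, $K=K_\nu$, $M=M(K)$, and $X$ is a manifold cobounding $M$ with
\[
b_2:=b_2(X)\leq2g+2h-1 .
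\]
Put $\pi=\pi_1X$. Let $A$ be the quotient of $\pi'/\pi''$ by its $\Z$-torsion. It is a finitely generated $\Z[t^{\pm1}]$-module. Define
\[
N_1=\ker(\pi'\to A),\qquad N_2(p^j)=[N_1,N_1]\,N_1^{p^j}\quad\text{for each prime power }p^j.
\]
We will find a map $\varphi\colon I\to A$ to which Lemma \ref{lem:encoding}(2) applies.

\subsection{The infection curves die}

\begin{lem}\label{lem:die}
For every prime power $p^j$, the map $\pi_1E(K)\to\pi/N_2(p^j)$ factors through $G_0$, and it kills the elements $[\mu,\zeta_z]$, $z\in Z_\nu$.
\end{lem}

\begin{proof}
Both $\pi/N_1$ and $\pi/N_2(p^j)$ satisfy the hypothesis of Theorem \ref{thm:rho}(2). Let $\psi$ be the map from $\pi_1M$ to one of them, and suppose that each $\psi(\pi_1E_i)$ is abelian. Then Theorem \ref{thm:rho} gives
\[
\Bigl|\sum_i\rho_{d_i}(J)\Bigr|\leq C(M(R))+2b_2<C(M(R))+4(g+h).
\]
If each $d_i$ is $1$, a prime power or $\infty$, then \eqref{eq:trefoil} and the choice of $J$ force $d_i=1$ for all $i$.

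Apply this first to $\pi/N_1$. Each $\pi_1E_i$ is normally generated by a nullhomologous curve, so it maps into the torsion-free abelian group $A$. We conclude that it maps into $N_1$. Its image in $\pi/N_2(p^j)$ then lies in the abelian $p$-group $N_1/N_2(p^j)$, and a second application shows that this image is trivial. So the map factors through $\pi_1E(R)/\nc{\eta^\nu}$, as claimed.
\end{proof}

In particular there is a homomorphism $G_0\to\pi/N_1$. It induces a map
\[
\varphi\colon I\to A,
\]
whose image is that of the Alexander module of $K$. This image is an $\OO$-module. For $z\in Z_\nu$ we have $(t-1)\varphi(z)=0$, and hence $\varphi(z)=0$.

\subsection{Enough of the Alexander module survives}

\begin{lem}\label{lem:rank}
The image of $\varphi$ has $\OO$-rank greater than $h$.
\end{lem}

\begin{proof}
Call this rank $r_0$. Apply Lemma \ref{lem:duality} with $D=\Q[t^{\pm1}]$ and the abelianization character. By Proposition \ref{prop:model}, $H_1(M;D)$ needs $2n+2k$ generators. Each of $L^\pm$ needs $r_0$ generators. The rank of $H_2(X;D)$ is at most $b_2$, as one sees by setting $t=1$. Since $g=k+n-2h$, we get
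\[
2n+2k\leq2r_0+2(k+n-2h)+2h-1 ,
\]
that is, $2r_0\geq2h+1$.
\end{proof}

\subsection{The equations hold}

\begin{lem}\label{lem:constraints}
For every $(a,b)\in\mathcal C$ we have $\varphi(a)\in\Z\varphi(b)$.
\end{lem}

\begin{proof}
Suppose that this fails for $\gamma=(a,b)$.

\emph{Step 1: a character.} The abelian group $\varphi(I)$ is finitely generated. So $\varphi(a)\notin\Z\varphi(b)+\ell^e\varphi(I)$ for some prime power $\ell^e$. Finitely generated $\Z[t^{\pm1}]$-modules are residually finite. Hence $A/\ell^e\varphi(I)$ has a finite quotient module $\bar A$ into which $\varphi(I)/\ell^e\varphi(I)$ injects. Passing to the $\ell$-primary part, we may assume that $\bar A$ is an $\ell$-group.

Choose a character $\chi\colon\bar A\to\mathbb C^\times$ with $\chi(b)=1$ and $\chi(a)\neq1$, where we omit $\varphi$ from the notation. Its values lie in $\Z[\xi]$ for a root of unity $\xi$ of $\ell$-power order. Every Galois conjugate of $\chi(a)-2$ has absolute value greater than $1$. So $\chi(a)-2$ lies in some maximal ideal $\mathfrak p$ of $\Z[\xi]$. Let $p$ be the rational prime below $\mathfrak p$.

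Let $D$ be the localization of $\Z[\xi][\tau]$ at the prime ideal generated by $\mathfrak p$. This is a discrete valuation ring in which $\tau$ and $\tau-1$ are units. Write $\kappa$ for its residue field. In $\kappa$ we have
\begin{equation}\label{eq:special}
\chi(a)=2,\qquad\chi(b)=1 .
\end{equation}

Choose a positive multiple $r$ of $6$ such that $t^r$ acts trivially on $\bar A$. A subscript $r$ will denote an $r$-fold cyclic cover or the corresponding subgroup. Define
\[
\psi\colon\pi_r\to D^\times,\qquad \psi(x\mu^{ri})=\chi(x)\tau^i\quad(x\in\pi').
\]

\emph{Step 2: the rank of $H_2(X_r;D_{\psi^{\pm1}})$ is at most $rb_2$.} This is the argument of Casson and Gordon \cite{CG}. The twisted chain complex is defined over $\Z[\xi][\tau^{\pm1}]$. Send $\xi$ to $1$ and reduce modulo $\ell$. This cannot lower the ranks of the homology modules, and it gives the chain complex of the infinite cyclic cover over $\F_\ell[\tau^{\pm1}]$, with $\tau=t^{\pm r}$. The second homology of that complex has rank at most $\dim H_2(X;\F_\ell)=b_2$ over $\F_\ell[t^{\pm1}]$. So it has rank at most $rb_2$ over $\F_\ell[\tau^{\pm1}]$.

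\emph{Step 3: the maps $H_1(M_r;D_{\psi^{\pm1}})\to H_1(X_r;D_{\psi^{\pm1}})$ vanish.} The target is a finitely generated $D$-module, so homomorphisms to the modules $D/\mathfrak p^jD$ separate its elements. Each such homomorphism is represented by a crossed homomorphism $\delta\colon\pi_r\to D/\mathfrak p^jD$, for the action $\psi^{\mp1}$. It suffices to show that $\delta$ is principal on $\pi_1M_r$.

The character $\psi$ is trivial on $N_1$. So $\delta|N_1$ is a homomorphism to an abelian group killed by $p^j$, and $\delta$ descends to $\pi_r/N_2(p^j)$. By Lemma \ref{lem:die} and \eqref{eq:central}, the element $\mu^r$ is central in the image of $\pi_1M_r$ in this quotient. For $x\in\pi_1M_r$, comparing $\delta(x\mu^r)$ with $\delta(\mu^rx)$ gives
\[
(\tau^{\mp1}-1)\,\delta(x)=(\psi(x)^{\mp1}-1)\,\delta(\mu^r).
\]
Since $\tau^{\mp1}-1$ is a unit, $\delta$ is principal on $\pi_1M_r$.

\emph{Step 4: an upper bound.} By Steps 2 and 3 and Lemma \ref{lem:duality}, each of the modules $H_1(M_r;D_{\psi^{\pm1}})$ is generated by $rb_2$ elements. The corresponding zeroth homology vanishes, as $\tau-1$ is a unit. Thus $\dim_\kappa H^1(M_r;\kappa_\psi)\leq rb_2$. The manifold $M_r$ is obtained from $E(K)_r$ by attaching one $2$-cell and one $3$-cell, so
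\begin{equation}\label{eq:h1upper}
\dim_\kappa H^1(E(K)_r;\kappa_\psi)\leq rb_2+1 .
\end{equation}

\emph{Step 5: a lower bound.} We have epimorphisms $\pi_1E(K)\to Q\to G_0$. By Lemma \ref{lem:die}, the restriction of $\psi$ to $\pi_1E(K)_r$ factors through $Q_r$. Inflation is injective on first cohomology. So, by Shapiro's lemma, the dimension in \eqref{eq:h1upper} is at least $\dim H^1(Q;V)$, where $V$ is the $r$-dimensional representation of $Q$ induced from $\kappa_\psi$.

As a representation of $Q'$, the space $V$ is the sum of the lines with characters $\chi\circ t^i$, for $i\in\Z/r$. Thus $Q''$, which contains the $y$'s and $b_2,\dots,b_s$, acts trivially. Let $V_0$ be the sum of the lines with $6\mid i$; it has dimension $r/6$. Since $t^6=1$ on $I$, equation \eqref{eq:special} shows that $a$ acts on $V_0$ by $2$ and that each $b_l$ acts on it by $1$.

Given $v_1,\dots,v_N\in V_0$, define an affine action of $\Pi*F(y)$ on $V$ as follows. The group $\Pi$ acts linearly, $y_{\gamma,j}$ acts by translation by $v_j$, and the remaining generators of $F(y)$ act trivially. Put $v_j=0$ for $j\notin\{1,\dots,N\}$. For every $j$, the word $w_{\gamma,j}$ acts by translation by
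\[
(a-2)v_j+\sum_{l=1}^s(b_l-1)v_{j+l}=0 .
\]
The words $w_{\gamma',j}$ with $\gamma'\neq\gamma$ and the elements $b_2,\dots,b_s$ also act trivially. So all the relations of $Q$ hold, and we obtain a $1$-cocycle on $Q$ with value $v_j$ on $y_{\gamma,j}$. Coboundaries vanish on these generators, because they act trivially on $V$. Hence
\[
\dim H^1(Q;V)\geq Nr/6=(2g+2h)r\geq rb_2+r .
\]
Since $r\geq6$, this contradicts \eqref{eq:h1upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The map $\varphi$ vanishes on $Z_\nu$, so it is $\nu$-admissible by Lemma \ref{lem:constraints}. Its image has rank greater than $h$ by Lemma \ref{lem:rank}. Lemma \ref{lem:encoding}(2) now gives $\nu\in S$.
\end{proof}

\subsection{Proofs of the main theorems}

Theorem \ref{thm:main} follows from Theorems \ref{thm:upper} and \ref{thm:lower}, together with \eqref{eq:lower} and \eqref{eq:upper}.

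For Theorem \ref{thm:undecidable}, let $S$ be recursively enumerable but not recursive. Take $h=2$ and any sufficiently large $g$. For $m=2g+1$ and for $m=2g+2$, each of the conditions $tu_4(K_\nu)\leq m$ and $\beta(K_\nu)\leq m$ is equivalent to $\nu\in S$. So are the conditions $sn(K_\nu)\leq g$ and $g_4(K_\nu)\leq g$. None of them can therefore be decided by an algorithm.

Finally, suppose that an algorithm computed one of the four invariants with error at most $c$. Take $h>2c+1$. The two ranges in Theorem \ref{thm:main} are then more than $2c$ apart, so the algorithm would decide membership in $S$. This is a contradiction. \qed

\end{document}
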